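# Statistical inference in generalized linear models with many parameters and arbitrary design

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we consider inference on a linear contrast in a generalized linear model with $n$ observations and a growing number $p$ of parameters. The design is fixed, and we only require that its maximal leverage $h$ is small. Existing theory needs either a special design or a condition such as $p^2\ll n$ or $p^{3/2}\ll n$. We show that neither is necessary. For bounded linear predictors and $h\le \exp(-6\sqrt{\log n})$, we construct debiased pseudo responses that can replace the responses of a linear oracle model, and we give finite-sample bounds for the resulting error. Weighted least squares on the pseudo responses is asymptotically normal and efficient for every contrast. This covers balanced designs with $p\le n^{1-\delta}$ for every $\delta>0$, as well as general systems of fixed effects. We also show that $h\to0$ alone is not sufficient. As an application, the couplings of the Sherrington–Kirkpatrick model on $d$ spins are recovered in polynomial time, at every temperature, from $d^{1+o(1)}$ samples. This exponent is optimal, and earlier bounds are of order $d^3$.

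## 1. Introduction

In this paper we ask how many parameters a generalized linear model can have before efficient inference on one of them becomes impossible. We compare the model with a linear oracle model that has the same design. We show that linear procedures in the oracle model can be imitated as soon as the leverages are moderately small.

For linear models the answer is classical. Least-squares contrasts are unbiased, and they are asymptotically normal when the maximal leverage tends to zero [12]. With a nonlinear link, each fitted value has a small bias caused by curvature. These biases add up over the nuisance parameters and can exceed the standard error. This is the incidental parameter problem of Neyman and Scott [17].

Our approach is taken from the work of Gregory, Mammen and Wahl [8] on sparse additive models. They first build a presmoother with large variance and negligible bias. In their bias correction, the error of an initial estimator enters only after multiplication by a small factor. They then apply the procedure of the oracle to the resulting pseudo responses. In our problem the curvature of the link plays the part of the nuisance component. One correction is not enough, so we design a step that can be iterated.

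We now state the problem. We observe independent variables
$$Y_i=g(\eta_i)+\epsilon_i,\qquad \eta=X\theta,\qquad \mathbb E\epsilon_i=0,\qquad i=1,\dots,n. \tag{1}$$
Here $g$ is known and increasing, and $X$ is a fixed $n\times p$ matrix of rank $p$ with column space $V$. Let $P$ be the orthogonal projection onto $V$ and put $h=\max_iP_{ii}$. Then $h\ge p/n$, and we call the design balanced if $h$ is of order $p/n$. In the oracle model one observes
$$Z_i=\eta_i+\epsilon_i/g'(\eta_i),\qquad i=1,\dots,n. \tag{2}$$
For exponential families, optimally weighted least squares in (2) attains the Cramér–Rao bound of (1).

Asymptotics with increasing dimension go back to Huber [12] and Haberman [9]. General results on the maximum likelihood estimator need roughly $p^2/n\to0$, see [11, 18]. Mammen [16] expanded robust regression estimators for $h$ slightly smaller than $n^{-1/3}$. The jackknife for general Z-estimators works for $p^{3/2}\ll n$ [14].

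More is known for special designs. Gaussian covariates can be treated with $p$ proportional to $n$ [20]. Panels with one set of effects admit corrections of first and higher order [5, 10], and panels with two sets of effects of comparable size are treated in [6].

The closest work is that of Bonhomme, Jochmans and Weidner [1]; see also [15, 19]. They construct estimating equations that are orthogonal to the nuisance parameters to any fixed order. Such equations need a preliminary estimator whose errors are small in a high moment. A leverage bound does not supply one. Roughly, the quadratic term in the $i$th fitted value is of size $h\sum_j|P_{ij}|$, which can be as large as $h^{3/2}n^{1/2}$. To our knowledge it has been open whether efficient inference is possible for general designs once $h\gg n^{-1/3}$.

We answer this question for all polynomial rates of $h$. Our correction uses Taylor polynomials evaluated at independent estimators, a known device in functional estimation, see e.g. [13]. The new ingredient is a clipped, monotone modification of the link. It makes the correction contract in mean square, even if the initial estimators are far off at some design points. The constants are large, and the construction is meant to show what is attainable, not to serve as a practical method.

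Section 2 treats one debiasing step with generic initial estimators. Section 3 iterates it to obtain pseudo responses, and Section 4 applies weighted least squares to them. Section 5 contains the application to spin glasses. All proofs are in Section 6.

## 2. Result for a generic debiasing step

We write $\|\cdot\|$ for the Euclidean and the operator norm, $\|v\|_I^2=\sum_{i\in I}v_i^2$, and $[x]_b$ for the point of $[-b,b]$ nearest to $x$. We assume the following for known numbers $2\le q\le\Lambda$ and $0<B\le\Lambda$.

- **(A1)** $\|\eta\|_\infty\le B$.
- **(A2)** On $[-B-1,B+1]$ we have $g'\ge1/\Lambda$ and $|g^{(k)}|\le\Lambda\, k!$ for all $k\ge1$.
- **(A3)** $\|\langle a,\epsilon\rangle\|_{L^q}\le\Lambda\|a\|$ for all $a\in\mathbb R^n$.

For logistic, probit and Poisson regression with fixed $B$, these hold with $q=3\log n$ and $\Lambda=O(\log n)$, by Cauchy's estimates and Bernstein's inequality.

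For a number $M\ge16$, chosen later, put
$$\sigma=2\Lambda^2\sqrt{2M},\qquad r=2e\sigma\sqrt h,\qquad \gamma=20\sigma r=320e\Lambda^4M\sqrt h .$$
We call $I\subset\{1,\dots,n\}$ a *block* if $\|v\|^2\le 2M\|v\|_I^2$ for all $v\in V$.

Let $t$ be a $V$-valued function of $(Y_i)_{i\in S}$. We call it a *$(\rho,\delta)$-pilot based on $S$* if there is a $V$-valued function $\xi$ of the same variables, possibly depending on $\eta$, such that
$$\mathbb E\xi=0,\qquad \|\langle a,\xi\rangle\|_{L^q}\le\sigma\|a\|\quad\text{for all }a\in\mathbb R^n, \tag{3}$$
and such that, with probability at least $1-\delta$,
$$\|\xi\|_\infty\le r/2,\qquad \|t-\eta-\xi\|\le\sqrt n\,\rho . \tag{4}$$
Thus the error consists of a centered part that is small at every design point and a remainder that is small only on average.

Let $t^0,\dots,t^K$ be pilots, $K\ge2$. Write $c_k=g^{(k)}/k!$ and $Q(u,y)=g(u+y)-g(u)-g'(u)y$. We define expansion points and estimates of the curvature term by
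$$u_i=[t_i^0]_B,\qquad \hat R_i=\sum_{k=2}^Kc_k(u_i)\prod_{l=1}^k[t_i^l-u_i]_r . \tag{5}$$
The corrected link is
$$G_i(x)=g(x)-Q(u_i,[x-u_i]_r)+\hat R_i .$$
For $|x-u_i|\le r$ it equals $g(u_i)+g'(u_i)(x-u_i)+\hat R_i$. Outside this window it runs parallel to $g$. Hence it is continuous with slope at least $1/\Lambda$. Given a block $I$, the new estimator solves the convex program
$$t\in\operatorname*{argmin}_{v\in V,\ \|v\|_\infty\le B+1}\ \sum_{i\in I}\Big(\int_0^{v_i}G_i(x)\,dx-Y_iv_i\Big). \tag{6}$$
Put $k_l=\max(l-1,1)$.

**Theorem 1.** *Suppose that (A1)–(A3) hold and $\gamma\le1$. Let $t^l$ be a $(\rho_l,\delta_l)$-pilot based on $S_l$, where $S_0,\dots,S_K$ and the block $I$ are disjoint. Then $t$ is a $(\rho,\delta)$-pilot based on the union of these sets, with*
$$\rho=4\sigma\Big(\sum_{l=0}^Kr^{k_l}\rho_l+r^{K+1}\Big),\qquad \delta=\sum_{l=0}^K\delta_l+ne^{-q}.$$

The remainders of the initial estimators are multiplied by at most $4\sigma r=\gamma/5$. This factor corresponds to the near-orthogonality constant in Theorem 1 of [8]. The noise level $\sigma$ does not increase, so the step can be repeated.

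## 3. A choice of pseudo responses

### 3.1. A choice of blocks

Let $T=\lceil\sqrt{\log n}\,\rceil+1$ and $M=4^T$. Assign each index to one of $M$ groups, uniformly and independently of everything else. Let $H_1$ be the union of the first $M/2$ groups and $H_2$ the union of the others. All probabilities below include this randomization.

### 3.2. A choice of initial estimators

The estimator of level $0$ is $t=0$. An estimator of level $s\ge1$ is given by (6) with $K=s+1$, where $t^l$ has level $s-k_l$. Every call of (6) in this recursion uses a new group as $I$. The number $m_s$ of groups used satisfies
$$m_0=0,\qquad m_s=1+2m_{s-1}+\sum_{j<s}m_j,$$
so that $m_s\le4^{s-1}$ by induction.

Using groups in $H_2$ only, compute the inputs $t^0,\dots,t^{T+1}$ of an estimator of level $T$. With $u_i$ and $\hat R_i$ from (5), put
$$\hat Y_i=u_i+\frac{Y_i-g(u_i)-\hat R_i}{g'(u_i)},\qquad i\in H_1 .$$
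For $i\in H_2$, define $u_i$ and $\hat Y_i$ by exchanging the two halves. In total at most $M=n^{o(1)}$ convex programs are solved.

### 3.3. A bound for the pseudo responses

Our only condition on the design is
$$h\le (5120e)^{-2}\Lambda^{-8}\exp(-5\sqrt{\log n}). \tag{7}$$
Since $M\le16\exp(1.5\sqrt{\log n})$, it implies $\gamma\le\exp(-\sqrt{\log n})$. We put $\Delta_n=5\Lambda^3\gamma$.

**Theorem 2.** *Suppose that (A1)–(A3) and (7) hold. Then for every $a\in\mathbb R^n$, with probability at least $1-n^2e^{-q}$,*
$$|\langle a,\hat Y\rangle-\langle a,Z\rangle|\le\Delta_n\|a\| .$$

If $\Lambda=O(\log n)$, then $\Delta_n=n^{o(1)}\sqrt h$ and $\Delta_n\to0$. The vector $a$ is arbitrary, so the same pseudo responses serve for every linear smoother.

## 4. The resmoothing estimator

Let $w:[-B,B]\to[1/\Lambda,\Lambda]$ be a $\Lambda$-Lipschitz weight function. Put $W=\operatorname{diag}(w(\eta_i))$ and $\hat W_j=\operatorname{diag}(w(u_i)1\{i\in H_j\})$. We compare
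$$\hat\theta^{(\mathrm{oracle})}=(X^\top WX)^{-1}X^\top WZ\qquad\text{and}\qquad \hat\theta=\frac12\sum_{j=1}^2(X^\top\hat W_jX)^{-1}X^\top\hat W_j\hat Y .$$
For $c\in\mathbb R^p$ let $s(c)^2=c^\top(X^\top WX)^{-1}c$. Define $\hat s(c)$ in the same way with $\hat W_1+\hat W_2$ in place of $W$.

**Theorem 3.** *(a) Under the assumptions of Theorem 2, for every $c\in\mathbb R^p$, with probability at least $1-n^2e^{-q}$,*
$$|c^\top\hat\theta-c^\top\hat\theta^{(\mathrm{oracle})}|\le\Delta_n\,s(c).$$

*(b) Consider logistic, probit or Poisson regression with fixed $B$. Let $w(\eta_i)=g'(\eta_i)^2/\operatorname{Var}(Y_i)$, so that $s(c)^2$ is the Cramér–Rao bound. Along any sequence of designs with $h\le\exp(-6\sqrt{\log n})$, parameters satisfying (A1), and contrasts $c\ne0$,*
$$\frac{c^\top(\hat\theta-\theta)}{s(c)}\xrightarrow{d}N(0,1),\qquad \frac{\hat s(c)}{s(c)}\xrightarrow{P}1 .$$

For balanced designs, part (b) allows $p\le n\exp(-7\sqrt{\log n})$. No sparsity and no model for the covariates is needed.

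For an $n_1\times n_2$ panel with individual and time effects, we have $h\le1/n_1+1/n_2+h'$. Here $h'$ is the maximal leverage of the covariates after the effects have been projected out. Thus $n_2$ may be an arbitrarily small power of $n_1$. If the observations are the edges of a graph and the effects enter as differences of vertex parameters, the same bound holds with $1/n_1+1/n_2$ replaced by the largest effective resistance of an edge.

The next result shows that Huber's condition $h\to0$ does not suffice for a nonlinear link. It is a quantitative non-identification argument in the spirit of Chamberlain [2].

**Theorem 4.** *There is a constant $C$ with the following property. For each $m\ge2$ and each multiple $n$ of $2m$, there is a logistic model with $h\le2/m$, $B=2$ and a contrast with $s(c)\le Cn^{-1/2}$, such that every estimator $\hat\vartheta$ satisfies*
$$\sup_{\|X\theta\|_\infty\le2}\mathbb P\big(|\hat\vartheta-c^\top\theta|\ge e^{-Cm^2\log m}\big)\ge\frac12 .$$

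For fixed $m$ there is no uniformly consistent estimator. With $h$ of order $(\log\log n/\log n)^{1/2}$, the error can still exceed $n^{-1/4}$. We do not determine the exact boundary between this order and $\exp(-6\sqrt{\log n})$.

## 5. The Sherrington–Kirkpatrick model

Fix an inverse temperature $\beta>0$. Let $J$ be a symmetric $d\times d$ matrix with zero diagonal. The variables $\sqrt d\,J_{jk}/\beta$, $j<k$, are independent, and are either all standard normal or all uniform signs. We observe $n$ independent samples from
$$\mu_J(x)\propto\exp(x^\top Jx/2),\qquad x\in\{-1,1\}^d .$$

Gaitonde and Mossel [7] showed that $J$ can be learned in polynomial time at high temperature. Chandrasekaran and Klivans [3] extended this to all temperatures, with $d^{1+o(1)}\varepsilon^{-4}$ samples for entrywise accuracy $\varepsilon$. For $\beta<0.295$, Daskalakis, Kandiros and Yao [4] obtain Frobenius accuracy $\varepsilon$ from $d^{2+o(1)}\varepsilon^{-2}$ samples. At the scale $\varepsilon\asymp d^{-1/2}$ of the couplings, both bounds are of order $d^3$.

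Each spin follows model (1) given the others. At low temperature little is known about this design, but its leverages can be bounded.

**Theorem 5.** *There are a constant $C_\beta$ and a polynomial-time estimator $\hat J$ with the following property. If $d\ge2$ and $n\ge d\exp(C_\beta\sqrt{\log d})$, then*
$$\max_{j,k}|\hat J_{jk}-J_{jk}|\le\frac{\exp(C_\beta\sqrt{\log n})}{\sqrt n}$$
*with probability at least $1-4e^{-d}-1/n$, where the probability includes the draw of $J$.*

*Conversely, every estimator satisfies $\mathbb P(\hat J=J)\le2^{nd-d(d-1)/2}$ for sign couplings, and $\mathbb P(|\hat J_{12}-J_{12}|\le\varepsilon)\le\varepsilon\sqrt{n+d/\beta^2}$ for Gaussian couplings.*

By rounding $\hat J$, sign couplings are recovered exactly from $d^{1+o(1)}$ samples, and order $d$ samples are necessary. For Gaussian couplings and $\varepsilon\le\beta/(4\sqrt d)$, the sample complexity of entrywise accuracy $\varepsilon$ is $\varepsilon^{-2+o(1)}$.

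## 6. Proofs

We use repeatedly that $\gamma\le1$ implies $r\le1/4$, $4\sigma r\le1$ and $\Lambda^2r\le\gamma/220$. We also use Markov's inequality in the form $\mathbb P(|U|>e\|U\|_{L^q})\le e^{-q}$.

### 6.1. Proof of Theorem 1

If a $V$-valued $\xi$ satisfies (3), then $\xi_i=\sum_jP_{ij}\xi_j$ and $\sum_jP_{ij}^2\le h$. Therefore
$$\|\xi_i\|_{L^q}\le\sigma\sqrt h=\frac r{2e},\qquad \mathbb P(\|\xi\|_\infty>r/2)\le ne^{-q}. \tag{8}$$

Let $\xi^l$ be the centered part of $t^l$ and put $b^l=t^l-\eta-\xi^l$. Let $\mathcal F_0$ be generated by $(Y_i)_{i\in S_0}$. Put
$$\bar u_i=\big[\eta_i+[\xi_i^0]_{r/2}\big]_B,\qquad y_i=\eta_i-\bar u_i .$$
These are $\mathcal F_0$-measurable, and $|y_i|\le r/2$. Define
$$\bar R_i=\sum_{k=2}^Kc_k(\bar u_i)\prod_{l=1}^k(y_i+\xi_i^l),\qquad \zeta_i=\bar R_i-\sum_{k=2}^Kc_k(\bar u_i)y_i^k .$$

**Lemma 1.** *(i) Conditionally on $\mathcal F_0$, the vector $\zeta$ is centered and $\|\langle a,\zeta\rangle\|_{L^q}\le4\Lambda\sigma r\|a\|$ for all $a$.*

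*(ii) If $\|\xi^l\|_\infty\le r/2$ for all $l$, then for all $i$ and all $x$ with $|x-\eta_i|\le r/2$,*
$$|G_i(x)-g(\eta_i)-g'(\bar u_i)(x-\eta_i)-\zeta_i|\le8\Lambda\Big(\sum_{l=0}^Kr^{k_l}|b_i^l|+r^{K+1}\Big).$$

*Proof.* (i) We condition on $\mathcal F_0$. The vectors $\xi^1,\dots,\xi^K$ remain independent and satisfy (3). Telescoping gives
$$\zeta_i=\sum_{k=2}^K\sum_{j=1}^k\xi_i^j\,\pi_i^{kj},\qquad \pi_i^{kj}=c_k(\bar u_i)\,y_i^{k-j}\prod_{l=1}^{j-1}(y_i+\xi_i^l).$$
Since $\pi^{kj}$ is independent of $\xi^j$, each term is centered. By independence and (8), $\|\pi_i^{kj}\|_{L^q}\le\Lambda r^{k-1}$. We apply (3) given $\pi^{kj}$, and then Minkowski's inequality in $L^{q/2}$:
$$\Big\|\sum_ia_i\pi_i^{kj}\xi_i^j\Big\|_{L^q}\le\sigma\Big\|\sum_ia_i^2(\pi_i^{kj})^2\Big\|_{L^{q/2}}^{1/2}\le\sigma\Lambda r^{k-1}\|a\| .$$
The claim follows from $\sum_{k\ge2}kr^{k-1}\le4r$.

(ii) Clipping is 1-Lipschitz and $|y_i+\xi_i^l|\le r$. Hence
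$$|u_i-\bar u_i|\le|b_i^0|,\qquad \big|[t_i^l-u_i]_r-(y_i+\xi_i^l)\big|\le|b_i^l|+|b_i^0| .$$
With $|c_k|\le\Lambda$ and $|c_k'|\le(k+1)\Lambda$ we obtain
$$|\hat R_i-\bar R_i|\le\Lambda\sum_{k=2}^K\Big((k+1)r^k|b_i^0|+r^{k-1}\sum_{l=1}^k(|b_i^l|+|b_i^0|)\Big)\le5\Lambda\sum_{l=0}^Kr^{k_l}|b_i^l| .$$
On $[-B,B]\times[-r,r]$ the two partial derivatives of $Q$ are bounded by $3\Lambda r^2$ and $2\Lambda r$. Since $|x-\bar u_i|\le r$,
$$|Q(u_i,[x-u_i]_r)-Q(\bar u_i,x-\bar u_i)|\le3\Lambda r|b_i^0| .$$
Thus $G_i(x)$ differs from $g(\bar u_i)+g'(\bar u_i)(x-\bar u_i)+\bar R_i$ by at most $8\Lambda\sum_lr^{k_l}|b_i^l|$. The latter expression equals
$$\sum_{k=0}^Kc_k(\bar u_i)y_i^k+g'(\bar u_i)(x-\eta_i)+\zeta_i .$$
By Taylor's theorem the sum is within $\Lambda r^{K+1}$ of $g(\eta_i)$. ∎

We now define the centered part of $t$ as the vector $\xi\in V$ that solves
$$\sum_{i\in I}v_i\big(g'(\bar u_i)\xi_i+\zeta_i-\epsilon_i\big)=0\qquad\text{for all }v\in V. \tag{9}$$
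The solution exists and is unique because $I$ is a block. It has the form $\xi=\mathcal L(\epsilon-\zeta)$, where the linear map $\mathcal L$ is $\mathcal F_0$-measurable and uses only the coordinates in $I$. Taking $v=\xi$ shows that $\|\mathcal L\|\le\Lambda\sqrt{2M}=\sigma/(2\Lambda)$.

The errors $(\epsilon_i)_{i\in I}$ are independent of $\mathcal F_0$. By (A3) and Lemma 1(i), $\xi$ is centered and
$$\|\langle a,\xi\rangle\|_{L^q}\le\frac\sigma{2\Lambda}(\Lambda+4\Lambda\sigma r)\|a\|\le\sigma\|a\| .$$
This proves (3).

By (8), with probability at least $1-\delta$, all $t^l$ satisfy (4) and $\|\xi\|_\infty\le r/2$. On this event $v^*=\eta+\xi$ is feasible in (6). Lemma 1(ii) gives
$$G_i(v_i^*)-Y_i=g'(\bar u_i)\xi_i+\zeta_i-\epsilon_i+\omega_i,\qquad \|\omega\|\le8\Lambda\sqrt n\Big(\sum_lr^{k_l}\rho_l+r^{K+1}\Big).$$
Put $b=t-v^*\in V$. Optimality of $t$ yields $\sum_{i\in I}(G_i(t_i)-Y_i)b_i\le0$. Together with the slope bound for $G_i$ and (9), this gives
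$$\frac{\|b\|_I^2}\Lambda\le\sum_{i\in I}\big(G_i(t_i)-G_i(v_i^*)\big)b_i\le-\sum_{i\in I}\big(G_i(v_i^*)-Y_i\big)b_i=-\sum_{i\in I}\omega_ib_i .$$
Hence $\|b\|\le\Lambda\sqrt{2M}\,\|\omega\|\le\sqrt n\,\rho$. ∎

### 6.2. Events

We use the matrix Chernoff inequality [21, Theorem 1.1] in the following form. Let $A_i$ be independent positive semidefinite $p\times p$ matrices with $\|A_i\|\le R$ and $\sum_i\mathbb EA_i=\mu\,\mathrm{Id}$. Then, for $0\le x\le1$,
$$\mathbb P\Big(\Big\|\sum_iA_i-\mu\,\mathrm{Id}\Big\|>x\mu\Big)\le2p\exp\Big(-\frac{x^2\mu}{3R}\Big). \tag{10}$$

Let $\phi_i^\top$ be the rows of a matrix whose columns form an orthonormal basis of $V$. For a group $I$, apply (10) to $A_i=1\{i\in I\}\phi_i\phi_i^\top$, with $R=h$, $\mu=1/M$ and $x=1/2$. Since $\gamma\le1$ implies $12Mhq\le1$, all groups are blocks with probability at least $1-2pMe^{-q}$. In the next subsection we condition on such a partition.

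### 6.3. Properties of the initial estimators

**Lemma 2.** *An estimator of level $s$ is a $(\Lambda\gamma^s,\,m_sne^{-q})$-pilot.*

*Proof.* For $s=0$ take $\xi=0$. For $s\ge1$, the induction hypothesis and $2r\le\gamma$ give
$$\sum_{l=0}^{s+1}r^{k_l}\rho_l+r^{s+2}=\Lambda\Big(2r\gamma^{s-1}+\sum_{j=1}^sr^j\gamma^{s-j}\Big)+r^{s+2}\le5\Lambda r\gamma^{s-1}. \tag{11}$$
Now apply Theorem 1 and $\gamma=20\sigma r$. ∎

Let $\mathcal E$ be the event that (4) holds for the inputs $t^0,\dots,t^{T+1}$ of both halves. Then $\mathbb P(\mathcal E^c)\le Mne^{-q}$.

In the next lemma, the notation of Section 6.1 refers to the inputs used for $H_1$. In particular, $\mathcal F_0$ is generated by responses in $H_2$. The same statement holds with the halves exchanged.

**Lemma 3.** *On $\mathcal E$ we have $|u_i-\eta_i|\le r$ for all $i\in H_1$. If $a$ is $\mathcal F_0$-measurable and supported on $H_1$, then*
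$$\mathbb P\big(\mathcal E\cap\{|\langle a,\hat Y-Z\rangle|>\Lambda^2\gamma\|a\|\}\big)\le2e^{-q}.$$

*Proof.* By (7), $\gamma^{T-1}\le1/n$. Since $h\ge1/n$, we have on $\mathcal E$
$$\|b^0\|\le\sqrt n\,\Lambda\gamma^{T-1}\le\Lambda\sqrt h\le r/2 .$$
This gives the first claim.

It follows that $\eta_i$ lies in the window where $G_i$ is affine, so $\hat Y_i-\eta_i=(Y_i-G_i(\eta_i))/g'(u_i)$. Lemma 1(ii) with $x=\eta_i$ and (11) yield
$$\hat Y_i-Z_i=\Big(\frac1{g'(u_i)}-\frac1{g'(\eta_i)}\Big)\epsilon_i-\frac{\zeta_i}{g'(u_i)}-\frac{\omega_i}{g'(u_i)},\qquad \|\omega\|\le40\Lambda^2r\sqrt h\le r .$$
The coefficient of $\epsilon_i$ is $\mathcal F_0$-measurable, and on $\mathcal E$ it is bounded by $2\Lambda^3r$. Conditionally on $\mathcal F_0$, apply Markov's inequality with (A3) to the first term and with Lemma 1(i) to the second. Outside an event of probability $2e^{-q}$, we get on $\mathcal E$
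$$|\langle a,\hat Y-Z\rangle|\le(2e\Lambda^4r+4e\Lambda^2\sigma r+\Lambda r)\|a\|\le\Lambda^2\gamma\|a\| .\qquad∎$$

### 6.4. End of proof of Theorem 2

Apply Lemma 3 to the restrictions of $a$ to $H_1$ and $H_2$. This gives the bound $2\Lambda^2\gamma\|a\|\le\Delta_n\|a\|$. The exceptional events have total probability at most $(3nM+4)e^{-q}$. From $\gamma\le1$ and $h\ge1/n$ we get $16\le M\le\sqrt n/800$, so this is less than $n^2e^{-q}$. ∎

### 6.5. Proof of Theorem 3

(a) After a linear change of parameters, $\tilde X=W^{1/2}X$ has orthonormal columns and $s(c)=\|c\|$. The rows of $\tilde X$ have squared norm at most $\Lambda^2h$. Put $E_j=\operatorname{diag}(1\{i\in H_j\})$, $\hat E_j=\hat W_jW^{-1}$ and
$$a=W^{1/2}\tilde Xc,\qquad a^j=W^{1/2}\hat E_j\tilde X(2\tilde X^\top\hat E_j\tilde X)^{-1}c .$$
Weighted least squares maps $\eta$ to $\theta$. Therefore
$$c^\top(\hat\theta-\hat\theta^{(\mathrm{oracle})})=\sum_{j=1}^2\Big(\langle a^j,\hat Y-Z\rangle+\langle a^j-E_ja,Z-\eta\rangle\Big). \tag{12}$$

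Apply (10) with $\mu=1/2$, $R=\Lambda^2h$ and $x=r$. Outside an event of probability $4pe^{-q}$, we get $\|2\tilde X^\top E_j\tilde X-\mathrm{Id}\|\le r$ for both $j$. On $\mathcal E$, Lemma 3 gives $\|\hat E_j-E_j\|\le\Lambda^2r$. Hence $\|2\tilde X^\top\hat E_j\tilde X-\mathrm{Id}\|\le3\Lambda^2r$, and consequently
$$\|a^j-E_ja\|\le6\Lambda^{5/2}r\|c\|,\qquad \|a^j\|\le2\Lambda^{1/2}\|c\| .$$

Given the partition, $a^j$ is supported on $H_j$ and depends only on the estimator $t^0$ used for $H_j$. By Lemma 3, the first inner product in (12) is at most $2\Lambda^{5/2}\gamma\|c\|$ in absolute value. By (A3) and the conditional Markov inequality, the second is at most
$$e\Lambda^2\|a^j-E_ja\|\le0.1\,\Lambda^{5/2}\gamma\|c\| .$$
The sum over $j$ is at most $\Delta_n\|c\|$. The exceptional events have total probability at most $(3nM+4p+6)e^{-q}\le n^2e^{-q}$.

(b) Take $q=3\log n$ and $\Lambda=C\log n$ with $C$ large. Then (7) holds for large $n$, and $\Delta_n\to0$. The oracle error $\sum_ia_i\epsilon_i/g'(\eta_i)$ is centered with variance $s(c)^2$. We have $|a_i|\le\Lambda^{3/2}\sqrt h\,s(c)$ and $\|a\|^2\le\Lambda s(c)^2$. So its third-moment Lyapunov ratio is at most $\Lambda^9\sqrt h\to0$, and (a) gives the normal limit. Finally, $\|\hat E_1+\hat E_2-\mathrm{Id}\|\le\Lambda^2r\to0$ on $\mathcal E$, which gives the claim on $\hat s(c)$. ∎

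### 6.6. Proof of Theorem 4

Put $z=m/(m+1)$ and divide the observations into strata of size $2m$. Each stratum has its own parameter $\alpha\in[0,1]$. Its predictor is $\alpha$ for $m$ observations and $z\alpha+\vartheta$ for the other $m$. The target is the common parameter $\vartheta\in[0,1]$.

After the stratum columns have been projected out, the column of $\vartheta$ has entries $-z/(1+z^2)$ and $1/(1+z^2)$. Its squared norm is at least $n/4$. This gives $h\le2/m$ and $s(c)\le Cn^{-1/2}$.

A response pattern with $s_1$ and $s_2$ successes in the two parts of a stratum has probability
$$\frac{y^je^{\vartheta s_2}}{A_\vartheta(\alpha)},\qquad y=e^{\alpha/(m+1)},\quad j=(m+1)s_1+ms_2,\quad A_\vartheta(\alpha)=(1+e^\alpha)^m(1+e^{z\alpha+\vartheta})^m .$$
Here $0\le j\le D=m(2m+1)$. Moreover $s_2=s_2(j)$, where $s_2(j)\in\{0,\dots,m\}$ is the residue of $-j$ modulo $m+1$.

Let $\alpha_k=k/D$ for $k=0,\dots,D$, with corresponding values $y_k$. Put $\nu_k=1/((D+1)A_0(\alpha_k))$, and let $\nu'$ solve the Vandermonde system
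$$\sum_k\nu_k'y_k^j=e^{-\vartheta s_2(j)}\sum_k\nu_ky_k^j,\qquad j=0,\dots,D.$$
The nodes lie in $[1,2]$ and are at least $1/(D(m+1))$ apart. So the coefficients of each Lagrange polynomial have absolute sum at most $(3D(m+1))^D$. Since $y_k^j\le e^{2m}$ and $\sum_k\nu_k\le1$,
$$|\nu_k'-\nu_k|\le\vartheta me^{2m}(3D(m+1))^D .$$
On the other hand, $\nu_k\ge(1+e)^{-2m}/(D+1)$. Hence all $\nu_k'$ are nonnegative for $\vartheta=\vartheta_m=2e^{-Cm^2\log m}$, if $C$ is large enough.

The weights $\nu_k'A_{\vartheta_m}(\alpha_k)$ under $\vartheta_m$ give the same pattern probabilities as the uniform weights under $\vartheta=0$. In particular, they sum to one. Draw the stratum parameters independently from one or the other of these two priors. The data then have the same law for $\vartheta=0$ and $\vartheta=\vartheta_m$. Under one of the two, any estimator errs by at least $\vartheta_m/2$ with probability at least $1/2$. ∎

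### 6.7. Proof of Theorem 5

*Local fields.* Put $\ell_j(x)=\sum_kJ_{jk}x_k$. We bound these fields by comparison with the model in which spin $j$ is removed, an idea taken from [3].

The law of $x_{-j}$ has density proportional to $\cosh\ell_j$ with respect to that model. Since $\cosh\ge1$, the density is at most $e^{|\ell_j|}$. The smaller model does not involve row $j$ of $J$, and $\mathbb Ee^{\lambda\ell_j(x)}\le e^{\beta^2\lambda^2/2}$ for fixed $x$.

Take $B=4\beta^2+4\beta\sqrt{\log n}$ and $\lambda=B/\beta^2\ge1$. From $e^{|\ell|}1\{|\ell|>B\}\le e^{B+\lambda(|\ell|-B)}$ we obtain
$$\mathbb E\,\mu_J(|\ell_j|>B)\le2e^{B-B^2/(2\beta^2)}\le2n^{-4}.$$
Thus, outside an event of probability $6n^{-2}$, all fields in all samples are bounded by $B$, and $\mu_J(|\ell_j|\le B)\ge1/2$ for all $j$.

*Leverage.* With probability at least $1-4e^{-d}$ we have $\|J\|\le L=C\beta$ for an absolute constant $C$ [22, Corollary 4.4.8]. Then $A=J+L\,\mathrm{Id}$ is positive semidefinite.

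We use the Hubbard–Stratonovich transformation. Let $x\sim\mu_J$, and let $U$ be $A^{1/2}x$ plus an independent standard normal vector. The joint density of $(x,U)$ is proportional to $\exp(\langle A^{1/2}U,x\rangle-\|U\|^2/2)$. Given $U$, the spins are therefore independent with variances $\cosh^{-2}\Phi_j$, where $\Phi=A^{1/2}U$.

Now $\Phi_j$ is the sum of $\ell_j(x)+Lx_j$ and an independent $N(0,L)$ variable. So $|\Phi_j|\le B+L+\sqrt L$ with probability at least $1/3$. It follows that
$$\Sigma=\mathbb E_{\mu_J}[xx^\top]\succeq\mathbb E\operatorname{Cov}(x\mid U)\succeq\kappa\,\mathrm{Id},\qquad \kappa=\tfrac13e^{-2(B+L+\sqrt L)} .$$

Apply (10) to the samples multiplied by $\Sigma^{-1/2}$, with $R=d/\kappa$ and $\mu=n$. Outside an event of probability $2d\,e^{-\kappa n/(12d)}$, the Gram matrix of the samples is at least $(\kappa n/2)\,\mathrm{Id}$. The same then holds for its principal submatrices. Hence the regression of any spin on the others has $h\le2d/(\kappa n)$.

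*Estimation.* Fix $j$, and condition on $J$ and on all spins other than $j$ in all samples. The bounds on $\ell_j$ and on the corresponding Gram submatrix depend only on these variables. The values of spin $j$ follow (1) with $g=\tanh$ and $\theta=(J_{jk})_{k\ne j}$.

The errors are bounded, and $|\tanh|\le2$ on the strip $|\operatorname{Im}z|\le1$. So (A1)–(A3) hold with $q=6\log n$ and $\Lambda=\exp(C_\beta'\sqrt{\log n})$. Condition (7) follows from an inequality of the form $n/d\ge\exp(C_\beta''\sqrt{\log n})$. This holds under our assumption on $n$ if $C_\beta$ is large enough.

Let $\hat J_{jk}=\langle a,\hat Y\rangle$ be the ordinary least-squares coefficient of spin $k$. Then $\langle a,\eta\rangle=J_{jk}$ and $\|a\|^2\le2/(\kappa n)$. By Theorem 2 and (A3),
$$|\hat J_{jk}-J_{jk}|\le(\Delta_n+e\Lambda^2)\sqrt{2/(\kappa n)}$$
outside an event of probability $(n^2+1)e^{-q}$. A union bound over $j,k$ gives the first claim for $C_\beta$ large enough.

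*Lower bounds.* The data take at most $2^{nd}$ values, and there are $2^{d(d-1)/2}$ equally likely sign matrices. This gives the first bound.

In the Gaussian case, condition on the data and on all couplings except $J_{12}$. The second derivative of the log posterior density is
$$-d/\beta^2-n\operatorname{Var}_{\mu_J}(x_1x_2)\ge-(n+d/\beta^2).$$
Comparing with a Gaussian function centered at the mode shows that the density is at most $\sqrt{(n+d/\beta^2)/(2\pi)}$. Integrating over an interval of length $2\varepsilon$ gives the second bound. ∎
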